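\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\OP}{O_{\mathbb P}}
\newcommand{\oP}{o_{\mathbb P}}
\DeclareMathOperator{\Ad}{Ad}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Global rigidity]{Global rigidity of exponentially mixing higher rank abelian actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
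We prove that a smooth action of $\ZZ^k\times\RR^\ell$, $k+\ell\ge2$, on a closed manifold is measurably isomorphic to an affine action on a space $K\backslash G/\Lambda$ whenever it is exponentially mixing for an absolutely continuous hyperbolic measure. Uniform hyperbolicity is not assumed. There is no condition on the manifold or on the multiplicities and resonances of the Lyapunov exponents. For $\ZZ^k$ the model is a finite quotient of a nilmanifold, and the exponents are logarithms of algebraic units. The proof rests on a cocycle superrigidity theorem and on generating relations between Lyapunov foliations.
\end{abstract}
\maketitle

\section{Introduction}

Let $A=\ZZ^k\times\RR^\ell$ with $k+\ell\ge2$, and let $A^0=\RR^\ell$. Let $\alpha$ be a $C^\infty$ action of $A$ on a closed manifold $M$ of positive dimension, preserving a probability measure $\mu$ that is absolutely continuous with respect to volume. We write $ax$ for $\alpha(a,x)$. The action is \emph{exponentially mixing} if there are $C_0,l,\eta>0$ with
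\begin{equation}\label{mix}
\Bigl|\int \varphi\cdot(\psi\circ a)\,d\mu-\int\varphi\,d\mu\int\psi\,d\mu\Bigr|\le C_0e^{-\eta|a|}\|\varphi\|_{C^l}\|\psi\|_{C^l}
\end{equation}
for all $a\in A$ and $\varphi,\psi\in C^\infty(M)$. The measure is \emph{hyperbolic} if the Oseledets space of the zero Lyapunov functional is the tangent space to the $A^0$-orbit. The standard examples are Weyl chamber flows of higher rank simple Lie groups, and hyperbolic $\ZZ^k$-actions by nilmanifold automorphisms whose nontrivial elements are ergodic \cite{GS}.

Katok and Spatzier proved that the standard examples are locally rigid \cite{KSp2}. Damjanovi\'c and Katok \cite{DK} treated partially hyperbolic restrictions by reading cycles of Lyapunov foliations as relations in a Lie group. Their method was extended to symplectic groups and non-generic restrictions by Zhenqi Wang \cite{W}, and further by Vinhage and Wang \cite{VW}. In all of this work the Lie group is given in advance.

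Behind it lies the expectation of Katok and Spatzier that a hyperbolic action which is genuinely of higher rank must come from a Lie group. This is known for Anosov actions on nilmanifolds \cite{RW1}, for totally Cartan actions \cite{SV}, and for totally Anosov actions with conformality and accessibility hypotheses \cite{DSVX}. Vinhage showed that for $\RR^k$-actions it is not enough to exclude rank one factors \cite{V}. Without uniform hyperbolicity, Katok and Rodriguez Hertz \cite{KR}, building on \cite{KKR}, classified actions of maximal rank; see \cite{U} for $\RR^k$. There the exponents are simple and in general position, and the models come from tori.

We show that exponential mixing can replace all assumptions on the rank and on the configuration of the exponents. In particular we allow negatively proportional exponents, so Weyl chamber flows are among the models.

\subsection{The main results}
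Let $G$ be a Lie group, $K$ a compact subgroup and $\Lambda$ a lattice. A map of $K\backslash G/\Lambda$ is \emph{affine} if it has the form $Kg\Lambda\mapsto K\sigma(g)g_0\Lambda$ for an automorphism $\sigma$ preserving $K$.

\begin{theorem}\label{th:1}
Suppose that $\mu$ is hyperbolic and $\alpha$ is exponentially mixing. Then there are a Lie group $G$ with finitely many components, a compact subgroup $K$, a lattice $\Lambda$, an affine action $\alpha_0$ of $A$ on $K\backslash G/\Lambda$, and an isomorphism of measure spaces
\[
\Psi:(K\backslash G/\Lambda,\mathrm{Haar})\to(M,\mu)
\]
conjugating $\alpha_0$ to $\alpha$. The two actions have the same Lyapunov exponents. On almost every stable leaf of a regular element, $\Psi$ agrees almost everywhere with a $C^\infty$ diffeomorphism onto a stable manifold. If $A=\RR^\ell$, then $\alpha_0$ is the action by left translations of a subgroup centralizing $K$.
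\end{theorem}

\begin{theorem}[Arithmeticity]\label{th:2}
If moreover $A=\ZZ^k$, then the model is an affine action on the quotient of a compact nilmanifold by a finite group of affine maps. The Lyapunov exponents and the entropy of every element are logarithms of algebraic units.
\end{theorem}

\begin{remark}
One cannot ask $\Psi$ to be a homeomorphism. Blow up a fixed point of a linear Cartan $\ZZ^2$-action on $\mathbb T^3$, as in \cite{KL}. Haar measure lifts to an absolutely continuous hyperbolic measure, and \eqref{mix} survives, as one sees by cutting off test functions near the exceptional divisor.

Products of volume preserving Anosov diffeomorphisms show that ergodicity cannot replace \eqref{mix}. We do not treat zero Lyapunov functionals transverse to the orbits.
\end{remark}

\subsection{Cocycle superrigidity and generating relations}
Theorems \ref{th:1} and \ref{th:2} follow from the next two theorems, which are proved in Sections \ref{sec:3} and \ref{sec:5}. From now on we assume the hypotheses of Theorem \ref{th:1}. An \emph{$A$-bundle} is a smooth vector bundle over $M$ with a smooth linear lift of $\alpha$.

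\begin{theorem}\label{th:3}
Every $A$-bundle has a measurable trivialization in which the action is given by $\pi(a)\kappa(a,x)$. Here $\pi$ is a representation of $A$ with positive real eigenvalues, and $\kappa$ is a cocycle into a compact group $K$ commuting with $\pi$. The extension $P=M\times K$ defined by $\kappa$ is ergodic.
\end{theorem}

Take $P$ and $K$ for the tangent bundle, and let $\fl$ be the Lie algebra of $L=A^0\times K^0$. We write $\chi$ for a coarse Lyapunov exponent, $C$ for a Weyl chamber and $W_C$ for its stable lamination (see Section \ref{sec:2}).

\begin{theorem}\label{th:4}
There is a simply connected Lie group $\widetilde G$ with Lie algebra $\fg=\fl\oplus\bigoplus_\chi\fu^\chi$, acting on $P$ and preserving the measure, such that:
\begin{enumerate}
\item the action is normalized by $A\times K$, and $\fl$ generates the action of $L$;
\item $A\times K$ acts on $\fg/\fk$ by $(a,\kappa)\mapsto\pi(a)\kappa$, and the weights of $A$ on $\fu^\chi$ belong to $\chi$;
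\item for each $C$, the sum of the $\fu^\chi$ with $\chi<0$ on $C$ is the Lie algebra of a nilpotent group $U_C$, whose orbit maps induce diffeomorphisms $U_C\to W_C(x)$ almost everywhere.
\end{enumerate}
\end{theorem}

The passage from constant frames on a compact extension to a transitive Lie group also appears in \cite{DSVX}, and in the work of Rodriguez Hertz and Zhiren Wang on real-analytic lattice actions \cite{RW2}. For lattices the frames come from Zimmer's superrigidity theorem, which has no abelian counterpart. Our replacement is Proposition \ref{abelian}, a version of the higher rank trick of \cite{KSp1} that needs no integrability.

The second difficulty is the relation between $\fu^\chi$ and $\fu^{-\chi}$. Its cycles lie in no stable leaf, and we have neither center manifolds nor analyticity. We show that these cycles close up to infinite order, and then prove a doubling inequality which forces them to close exactly. This step borrows polynomial divergence from Ratner \cite{Ra} and random subdivision from \cite{BLR}. The use of \eqref{mix} at exponentially small scales is in the spirit of \cite{DKR}.

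\subsection{Proof of Theorem \ref{th:1}}
Let $G$ be the group of transformations of $P$ generated by $\widetilde G$ and $K$. It is a quotient of $\widetilde G\rtimes K$, and by Mackey's point realization theorem we may assume that it acts pointwise.

A $G$-invariant function is a function on $M$ that is constant along $W_C$, $W_{-C}$ and $A^0$. It is therefore constant on each of the countably many rectangles of (P2) below. So the $G$-invariant $\sigma$-algebra is atomic. It is also $A$-invariant, hence trivial by mixing.

Let $p$ lie over a typical point of a rectangle. Almost every point over that rectangle can be written as $w\kappa aup$ with $u\in U_C$, $a\in A^0$, $\kappa\in K$, $w\in U_{-C}$. The parameters given by the product structure form a set of positive Haar measure, and distinct ones give distinct points. Thus $Gp$ has positive measure and the stabilizer of $p$ in $\widetilde G$ is discrete. It follows that $G$ has Lie algebra $\fg$, that $P=G/\Lambda$ for a lattice $\Lambda$, and that $M=K\backslash G/\Lambda$.

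Each $a\in A$ normalizes $G$ and commutes with $K$, so it is affine. Also $A^0\subset G$. The assertions on exponents and leaves are (2) and (3) of Theorem \ref{th:4}. \qed

\subsection{Proof of Theorem \ref{th:2}}
Now the zero weight space of $\fg$ is $\fk$. For a regular $a$, let $D$ be the derivation acting by $\lambda(a)$ on the space of weight $\lambda$. On the semisimple quotient of $\fg$ it is inner, given by an element of weight zero, hence by an element of $\fk$. Its eigenvalues there are both real and imaginary, so it vanishes there. A derivation maps the radical into the nilradical $\mathfrak n$. Hence $\fu^\chi\subset\mathfrak n$ for all $\chi$. Since $K$ acts faithfully and semisimply on $\fg/\fk$, we get $\fg=\mathfrak n\rtimes\fk$.

Thus $P=(N\rtimes K)/\Lambda$, with $N$ simply connected nilpotent and $K\subset\mathrm{Aut}(N)$. Lattices in this group are cocompact. By Auslander's theorem \cite{A}, $\Lambda\cap N$ is a lattice in $N$ and has finite index in $\Lambda$. This gives the model. The linear part of $\alpha_0(a)$ preserves $\Lambda\cap N$, so its eigenvalues and their moduli are algebraic units. The assertion on entropy follows from Pesin's formula. \qed

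\section{Preliminaries}\label{sec:2}

\subsection{Basic settings}
Identities between measurable objects are understood after discarding null sets. Put $\fa=A\otimes\RR$, and let $[v]\in A$ be a point nearest to $v\in\fa$. Every $A$-bundle has an Oseledets splitting $V=\bigoplus V^\lambda$, $\lambda\in\fa^*$. So does every subquotient of it by invariant measurable subbundles.

For $TM=\bigoplus E^\lambda$, a \emph{coarse exponent} $\chi$ is a class of positively proportional nonzero functionals, and $E^\chi$ is the sum of their spaces. The \emph{Weyl chambers} are the components of $\fa\setminus\bigcup\ker\chi$, and their elements are \emph{regular}. We use the following standard facts.

\smallskip
\noindent\textbf{(P1)} \cite{BP,LY,BRW} The stable manifolds $W_C(x)$ of $a\in C\cap A$ depend only on $C$. They are contracted, in the leaf metric, by every sequence $a_n\to\infty$ whose directions converge in $C$. There are coarse Lyapunov manifolds $W^\chi(x)$ tangent to $E^\chi$. If $\chi<0$ on $C$, they lie in $W_C(x)$ and are contracted by $C\cap A$. All these laminations are $A$-invariant, and the conditional measures of $\mu$ on them are equivalent to leaf volume. For $a\in C\cap A$ there is a measurable partition $\xi$ subordinate to $W_C$ such that $\xi_j=(ja)\xi$ increases to the partition into points.

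\smallskip
\noindent\textbf{(P2)} (Absolute continuity \cite{BP}.) For each $C$, almost all of $M$ is covered by countably many \emph{rectangles}. A rectangle is the set of intersection points of two compact continuous families of discs, one in the leaves $W_C$ and one in the leaves $A^0W_{-C}$. Each disc of the first family meets each disc of the second once, transversally. On the rectangle, $\mu$ is equivalent to volume, and volume is boundedly equivalent to the product of the leaf volumes.

\smallskip
\noindent\textbf{(P3)} (Normal forms \cite[Corollary 2.4, Theorem 2.5]{KS}.) Let $f$ be a $C^\infty$ diffeomorphism of a closed manifold, with an ergodic invariant measure whose negative exponents are $\lambda_i$. There is a measurable family of $C^\infty$ charts $W^s(x)\to E^s(x)$ in which the following are sub-resonance polynomials, up to translations: the map $f$, every commuting smooth measure preserving diffeomorphism, and the changes of chart along a leaf. Sub-resonance means that, if coordinates of exponent $\lambda_i$ have weight $|\lambda_i|$, then each component has weighted degree at most its own weight.

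\begin{lemma}\label{poly}
Let $a\in C\cap A$ and let $V$ be an $A$-bundle. There are measurable $A$-equivariant families of finite-dimensional spaces $\cP^0_x$ of smooth functions on $W_C(x)$, and $\cP^1_x$ of smooth sections of $V$ over $W_C(x)$, which depend only on the leaf. The space $\cP^0_x$ contains the normal coordinates for $a$, and $\cP^1_x$ spans every fiber. Elements of both spaces are determined by their jets of some fixed order at $x$.
\end{lemma}
\begin{proof}
For $\cP^0$ take the polynomials in normal coordinates of weighted degree at most a large constant. For $\cP^1$, compose the action of $a$ on $V^*$ with a scalar that makes it contract the fibers. Apply (P3) on $\mathbb P(V^*\oplus\RR)$, with $\mu$ placed on the zero section. The stable manifolds are the total spaces $V^*|_{W_C(x)}$. The polynomials of bounded weighted degree on them form finite-dimensional spaces preserved by $A$ and by fiber dilations. These spaces therefore contain the fiberwise linear parts of their elements. Let $\cP^1$ consist of these linear parts.
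\end{proof}

A \emph{wall datum} $(C,\chi,b,F)$ is defined as follows. The exponent $\chi$ is negative on $C$, the hyperplane $\ker\chi$ contains a codimension one face of $C$, and $b\neq0$ lies in the relative interior of that face. Choose $a\in C\cap A$ with direction close to that of $b$. Then $F\subset W_C$ is the strong stable lamination of $a$ tangent to $\bigoplus_{\lambda(b)<0}E^\lambda$. Every $\chi$ occurs in a wall datum.

In normal coordinates for $a$, the leaves of $F$ are parallel affine subspaces. So $F$ is smooth inside $W_C(x)$ and complementary to $W^\chi$ at $x$. The quotient $W_C(x)/F$ has a canonical volume up to a scalar, because sub-resonance maps have constant Jacobian. All elements with direction near that of $b$ contract $F$, including some with $\chi>0$.

\subsection{Random points and paths}
We write $Y_n=\OP(r_n)$ if $Y_n/r_n$ is tight, and $Y_n=\oP(r_n)$ if it tends to zero in probability. We often omit the index $n$. Random points $x_n$ are \emph{contiguous} if $\mu(E_n)\to0$ implies $\mathbb P(x_n\in E_n)\to0$. Any fixed measurable function is then $\OP(1)$ at $x_n$.

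Let $W$ be one of $W_C$, $W^\chi$, $F$, the $A^0$-orbits, or $M$ itself. An \emph{$r$-step} along $W$ is a random pair $(x,y)$, where $x$ has law $\mu$ and $y$ is uniform in the $r$-ball about $x$ in $W(x)$. By Lebesgue differentiation the law of $y$ tends to $\mu$ in total variation as $r\to0$. A bounded sequence of functions $f_n$ is \emph{slow along $W$ at scale $r_n$} if $f_n(x)-f_n(y)=\oP(1)$ for $Tr_n$-steps, for every fixed $T$.

\begin{lemma}\label{path}
Let $r_n\to0$ and let $(x,y)$ be an $r_n$-step in $M$. With probability tending to one, $x$ is joined to $y$ by three legs, along $W_C$, $A^0$ and $W_{-C}$. For every $\varepsilon>0$ there is $T$ such that, for large $n$ and off an event of probability $\varepsilon$, the law of each leg is at most $T$ times that of a $Tr_n$-step. Given a wall datum, the first leg can be replaced by two such legs, along $W^\chi$ and $F$.

In particular, a sequence that is slow along the legs is slow in $M$.
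\end{lemma}
\begin{proof}
By the density theorem we may assume that $x$ and $y$ lie in one rectangle, in a part where the density of $\mu$ is bounded above and below. Let $z$ be the intersection of the $W_C$-disc of $x$ with the $A^0W_{-C}$-disc of $y$. By transversality $z$ is $O(r_n)$-close to both points. By (P2) its density given $x$ is $O(r_n^{-\dim W_C})$, and the analogous bound holds given $y$. Split the second disc smoothly into $A^0$-orbits and $W_{-C}(y)$, and the first into $F$-leaves and $W^\chi(x)$. The same density bounds hold for the resulting legs. They show in turn that each vertex is contiguous, which gives the claim.
\end{proof}

If $f_n$ is slow in $M$ at scale $r_n$, it is $o(1)$-close in $L^1(\mu)$ to its mollification at that scale. So \eqref{mix} gives the following.

\begin{lemma}\label{decor}
There is $\eta_0>0$ such that $\mathrm{Cov}(f_n,g_n\circ a_n)\to0$ whenever $a_n\to\infty$ and $f_n,g_n$ are slow in $M$ at a scale $r_n\ge e^{-\eta_0|a_n|}$. The same holds for the diagonal action on $M\times M$.
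\end{lemma}

\begin{lemma}\label{wall}
Fix a wall datum and put $b_n=[nb]$. Suppose that for every $\varepsilon>0$, at scale $e^{-\varepsilon n}$, the sequence $f_n$ is slow in $M$ and $f_n\circ(-b_n)$ is slow along $F$. Then $f_n-\int f_n\to0$ in probability. In particular a measurable function on $M$ that is constant along $F$ is constant.
\end{lemma}
\begin{proof}
Each of $W^\chi$ and $W_{-C}$ is contracted by regular rational directions arbitrarily close to $-b$. Also the Lipschitz constant of $a$ is $e^{O(|a|)}$. So $-b_n$ maps an $e^{-\varepsilon n}$-step along $W^\chi$, $W_{-C}$ or $A^0$ to two contiguous points at distance $\OP(e^{-\varepsilon n/2})$. Since $f_n$ is $o(1)$-close to an $O(e^{\varepsilon n/4})$-Lipschitz function, $g_n=f_n\circ(-b_n)$ is slow along these three laminations. By Lemma \ref{path} it is slow in $M$. Lemma \ref{decor} gives $\mathrm{Var}f_n=\mathrm{Cov}(f_n,g_n\circ b_n)\to0$. Finally, a fixed bounded function is slow at every scale $r_n\to0$, by Lusin's theorem.
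\end{proof}

\section{Proof of Theorem \ref{th:3}}\label{sec:3}

\subsection{Holonomies}
A \emph{holonomy} along $W_C$ for a Lie group valued cocycle $c$ is a Borel map $H(x,y)$, defined for points of a conull set lying on a common leaf, with
\[
H(y,z)H(x,y)=H(x,z),\qquad c(a,y)H(x,y)=H(ax,ay)c(a,x).
\]
On the atoms of $\xi$ we have $H(x,y)=h(y)h(x)^{-1}$ with $h$ measurable. Hence Lusin's theorem gives
\begin{equation}\label{lusin}
H(x_n,y_n)\to1\quad\text{in probability}
\end{equation}
whenever $x_n,y_n$ are contiguous and their leaf distance tends to zero. Only the first identity is used here.

We say that $c$ \emph{has holonomies} if it has one along every $W_C$. A linear cocycle is \emph{subexponential} if $n^{-1}\log\|c(na,\cdot)^{\pm1}\|\to0$ in probability for all $a$. The next lemma is a form of Ledrappier's invariance principle \cite{L}. We include a proof that avoids integrability.

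\begin{lemma}\label{inv}
A holonomy of a subexponential cocycle preserves every invariant measurable subbundle.
\end{lemma}
\begin{proof}
Passing to an exterior power, consider an invariant line field $e(x)$. Trivialize so that $H=1$ on the atoms of $\xi$. Then $c_j(x)=c(ja,(-ja)x)$ is $\xi_j$-measurable. It suffices to show that $e$ is $\xi$-measurable. If not, after replacing $a$ by a multiple, there is a Lipschitz function $\varphi$ on projective space with $|\varphi|\le1$ and
\[
\beta=\|\EE(\varphi(e)|\xi_1)-\EE(\varphi(e)|\xi_0)\|_1>0 .
\]
Let $\hat e$ be $e$ rounded to precision $\exp(-\varepsilon n)$. Its entropy is $O(\varepsilon n+1)$. Uniformly for $j\le n$, the function $\varphi(e((-ja)x))$ is $o(1)$-close in $L^1$ to $\varphi(c_j^{-1}\hat e)$. So for large $n$ the conditional laws of $\hat e$ given $\xi_{j+1}$ and given $\xi_j$ differ in norm by at least $\beta/2$ on average. By Pinsker's inequality the conditional entropy of $\hat e$ drops by at least $\beta^2/8$ at each $j<n$. This is impossible for small $\varepsilon$.
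\end{proof}

\begin{lemma}\label{hol}
For an $A$-bundle $V$, the subexponential cocycle $e^{-\lambda(a)}a|_{V^\lambda}$ has holonomies.
\end{lemma}
\begin{proof}
The fibers of $\cP^1$ are identified along $W_C$. By \eqref{lusin} this identification preserves forward growth rates under a generic $a\in C\cap A$. So it preserves the forward Oseledets filtration, and induces holonomies on the graded pieces $(\cP^1)^\lambda$; compare \cite[\S4]{EM}. Evaluation maps $(\cP^1)^\lambda$ onto $V^\lambda$, and by Lemma \ref{inv} the holonomy preserves the kernel.
\end{proof}

Let $\kappa(a,x)$ be a cocycle with holonomies into a compact Lie group $K$. On $P=M\times K$ put
\[
a(x,\kappa')=(ax,\kappa(a,x)\kappa'),\qquad \kappa(x,\kappa')=(x,\kappa'\kappa^{-1}).
\]
The holonomies lift the leaves $W_C$ to $P$. The lift of $W^\chi$ does not depend on the chamber. Indeed, the bi-invariant distance between two holonomies is $A$-invariant, and it tends to zero by \eqref{lusin}. Contiguity, holonomies and \eqref{lusin} make sense on $P$. Assume that $P$ is ergodic, and let $K$ act orthogonally on $\RR^m$.

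\begin{lemma}\label{indep}
Let $f_n,g_n:P\to\RR^m$ be uniformly bounded and $K$-equivariant, with weak limits $f,g$. Suppose that $f_n(p)-f_n(q)\to0$ in measure on pairs in a leaf of $A^0W_C$, and likewise for $g_n$ and $W_{-C}$. Then $\int\langle f_n,g_n\rangle\to\int\langle f,g\rangle$. The same holds on $P\times M$ with the product leaves.
\end{lemma}
\begin{proof}
On a rectangle with coordinates $(u,s)$ the integral equals
\[
\iint\langle f_n^*(u),R(u,s)g_n^*(s)\rangle\,du\,ds+o(1).
\]
Here $R$ is a fixed integrable matrix function, formed from the density and the holonomies. Approximate $R$ in $L^1$ by finite sums of products.
\end{proof}

\subsection{Abelian cocycles}

\begin{proposition}\label{abelian}
Let $c:A\times P\to\RR^m$ be Borel and $K$-equivariant, with $c(a+a',p)-c(a,a'p)-c(a',p)$ independent of $p$. Suppose that $c$ has holonomies, so that
\[
c(a,q)-c(a,p)=H(ap,aq)-H(p,q)
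\]
along each $W_C$. Then there is a measurable $K$-equivariant $\psi$ such that $c(a,p)-\psi(ap)+\psi(p)$ is independent of $p$.
\end{proposition}

\begin{proof}
Write $c=c^\perp+c^K$, where $c^K$ is the component in the $K$-fixed subspace. Then $c^\perp$ is a true cocycle and $c^K$ is a function on $A\times M$. So
\[
\Phi(a)=c(a,p)-c^K(a,x')
\]
is a true cocycle for the diagonal action on $P\times M$. The antisymmetrization of the constant in the hypothesis is Borel and biadditive, hence a bilinear form $\omega$, and
\begin{equation}\label{omega}
c(a',ap)-c(a',p)=c(a,a'p)-c(a,p)+\omega(a,a').
\end{equation}
We claim that $\{\Phi(a):a\in A\}$ is tight. Suppose not.

\smallskip\noindent\emph{Step 1: rescaling.}
Let $Z$ be the smooth map of $\RR^m$ into a Hilbert space with $\langle Z(x),Z(y)\rangle=e^{-|x-y|^2/2}$. Put $D(x)=\|Z(x)-Z(0)\|^2$ and $\cE_t(a)=\EE D(t\Phi(a))$. The function $\sqrt{\cE_t}$ is even and subadditive. It tends to zero locally uniformly as $t\to0$, while $\sup_a\cE_t(a)$ stays bounded below.

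Fix a basis $e_i\in A$ of $\fa$ consisting of regular elements, and a small $\delta>0$. For small $t$ there is a least positive integer $R$ with $\max_i\cE_t(Re_i)\ge\delta$. As $t\to0$ we have $R\to\infty$, and this maximum tends to $\delta$. Put
\[
\Phi_t(v)=t\Phi([Rv]),\qquad \cE(v)=\lim_{\delta\to0}\lim_{t\to0}\delta^{-1}\cE_t([Rv]).
\]
Here and below, limits are taken in this order, along fixed ultrafilters on sequences. Then $\sqrt{\cE}$ is even, subadditive and locally bounded on $\fa$, and $\cE(e_i)=1$ for some $i$.

\smallskip\noindent\emph{Step 2: $\cE$ is linear on each chamber.}
Let $v,w\in C$, $X=t\Phi([Rv])$ and $Y=-t\Phi(-[Rw])$. Then $X+Y$ has the law of $t\Phi([Rv]+[Rw])$. By \eqref{lusin}, as $t\to0$, $X$ becomes constant along $W_C$ and $Y$ becomes constant along $W_{-C}$.

Both also become invariant under $A\times A$. Indeed, by \eqref{omega}, moving one coordinate by $ja$ changes $X$ by $\pm jt\omega(a,[Rv])+\oP(1)$, without changing its law. For small $\delta$ we have $\mathbb P(|X|\le1)>3/4$, so this shift is at most $2+o(1)$ for every integer $j$. Hence $t\omega(a,[Rv])\to0$.

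It follows that weak limits of bounded Lipschitz functions of $X$ or $Y$ are constant. So Lemma \ref{indep} decorrelates equivariant such functions of $X$ from those of $Y$. Put $\rho(x)=\min(|x|,1)$. Let $\tilde x$ be obtained from $x$ by retracting $x^\perp$ and $x^K$ separately to the unit ball. Taylor's formula gives
\[
|D(x+y)-D(x)-D(y)-2\langle\tilde x,\tilde y\rangle|\le \mathrm{const}\cdot\rho(x)\rho(y)(\rho(x)+\rho(y)).
\]
We have $\EE\tilde X=0$, by $K$-invariance for one component and by antisymmetry for the other. Also $\EE\rho(X)^2$ and $\EE\rho(Y)^2$ are $O(\delta)$. So the defect of additivity is $O(\delta^{3/2})$, and $\cE(v+w)=\cE(v)+\cE(w)$. Being nonnegative and additive, $\cE$ is linear on $C$. Subadditivity of $\sqrt{\cE}$ then makes $\cE$ continuous on $\fa$.

\smallskip\noindent\emph{Step 3: isolating one wall.}
Take a two-dimensional subspace containing $e_i$, where $\cE(e_i)=1$. On it $\cE$ is even, continuous, piecewise linear and nonzero. So $\cE=\sum_jc_j|\lambda_j|$ there, with pairwise non-proportional linear forms $\lambda_j$ and $c_1\ne0$. Let $b_j$ span $\ker\lambda_j$, and choose $e$ with $\lambda_1(e)=1$.

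Let $\sigma$ be the convolution of the differences of point masses $\delta_{e}-\delta_0$ and $\delta_{b_j}-\delta_0$, $j\ge2$. Its image under $\lambda_j$ vanishes for $j\geq2$. Its image under $\lambda_1$ has a nonzero compactly supported distribution function $\phi$. Put
\[
Z_v=\delta^{-1/2}\int Z(\Phi_t(v+w))\,d\sigma(w).
\]
Since $\sigma$ has total mass zero,
\begin{equation}\label{gram}
\begin{split}
\lim\EE\langle Z_v,Z_{v'}\rangle&=-\frac12\iint\cE(v+w-v'-w')\,d\sigma(w)\,d\sigma(w')\\
&=c_1\int\phi(s)\,\phi(s+\lambda_1(v-v'))\,ds .
\end{split}
\end{equation}

\smallskip\noindent\emph{Step 4: the contradiction.}
Fix $s$ larger than the diameter of the support of $\phi$. Let $\Gamma$ be the Gram matrix of the $m+1$ vectors $Z_{jse}$, $0\le j\le m$. Let $\Gamma'$ be that of the vectors $Z_{jse+Tb_1}$. By \eqref{gram}, $\EE\Gamma$ tends to a nonzero multiple of the identity, and $\EE\|Z_v-Z_{v+Tb_1}\|^2\to0$. So $\EE|\Gamma-\Gamma'|\to0$ for every fixed $T$.

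For fixed $\delta$, the matrix $\Gamma$ is a bounded $K$-invariant Lipschitz function of finitely many differences $\Phi_t(v)-\Phi_t(w)$. Thus it is a function on $M\times M$, and $\Gamma'=\Gamma\circ[RTb_1]+\oP(1)$. Choose $C_1$, independent of $\delta$ and $T$, so large that the elements $[Rv]$ occurring in $\Gamma$ map $e^{-C_1R}$-steps to pairs at leaf distance $o(1)$. By \eqref{lusin}, \eqref{omega} and Lemma \ref{path}, $\Gamma$ is slow at scale $e^{-C_1R}$.

For $T$ large, Lemma \ref{decor} shows that $\Gamma$ and $\Gamma'$ become independent as $t\to0$. Hence $\lim\EE|\Gamma-\EE\Gamma'|\le\lim\EE|\Gamma-\Gamma'|=0$, and $\Gamma$ tends in probability to an invertible matrix. On the other hand $\Phi_t(v)=\OP(\sqrt\delta)$. By Taylor's formula every $Z_v$ lies within $\OP(\sqrt\delta)$ of the $m$-dimensional range of $dZ(0)$. So $\det\Gamma\to0$ in probability. This contradiction proves the claim.

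\smallskip\noindent\emph{Step 5: conclusion.}
A tight $\RR^m$-valued cocycle over an ergodic action is a coboundary \cite{MS}. The transfer function of $c^\perp$ is unique up to a constant. It can therefore be made equivariant, since an affine action of $K$ has a fixed point. Let $\psi(x,x')$ be a transfer function for $c^K(a,x)-c^K(a,x')$. Then $\psi(x,x')+\psi(x',x'')+\psi(x'',x)$ is invariant, hence constant. So $\psi(x,x')=\psi_1(x)+\psi_2(x')$, and $\psi_1$ serves for $c^K$.
\end{proof}

\subsection{Proof of Theorem \ref{th:3}}
Let $c$ be the direct sum of the cocycles of Lemma \ref{hol}, conjugated into its algebraic hull $\mathsf H$. This hull is amenable \cite[\S9.2]{Z}. So $\mathsf H=K\rtimes S$ as a semidirect product with $S$ normal, where $K$ is compact and $S$ is connected and triangular over $\RR$. By Chevalley's theorem $\mathsf H$ is the stabilizer of a line in a rational representation. Lemma \ref{inv} then shows that the holonomies take values in $\mathsf H$.

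The $K$-component $\kappa$ of $c$ has hull $K$, so it defines an ergodic extension $P$. Over $P$ consider
\[
s(a,(x,\kappa'))=(\kappa(a,x)\kappa')^{-1}c(a,x)\kappa' .
\]
This is an $S$-valued cocycle with holonomies, and $s(a,\kappa p)=\kappa s(a,p)\kappa^{-1}$.

Let $N_1\supset N_2\supset\cdots$ be the lower central series of the unipotent radical of $S$. Apply Proposition \ref{abelian} in the vector group $S/N_1$. Lift the transfer function equivariantly, by exponentiating a $K$-invariant complement. After this conjugation $s$ is constant modulo $N_1$. The constant is trivial because $c$ is subexponential.

Suppose now that $s$ takes values in $N_1$ and is constant modulo $N_j$. Modulo $N_j$, the action conjugates the holonomies by constant unipotent elements. A polynomial sequence tending to $1$ is constant, so by \eqref{lusin} the holonomies lie in $N_j$. Write $s(a,p)=s_0(a)z(a,p)$, with $s_0(a)$ fixed by $K$ and $z\in N_j$. Since $N_j/N_{j+1}$ is central in $N_1/N_{j+1}$, the class of $z$ satisfies the hypotheses of Proposition \ref{abelian}. So $s$ can be made constant modulo $N_{j+1}$.

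After finitely many steps $s$ is a unipotent representation commuting with $K$. Restoring the factors $e^{\lambda(a)}$ gives $\pi$. We have found a \emph{constant frame}, that is, isomorphisms $\tau(p):\cV\to V_x$ with
\[
a\,\tau(p)=\tau(ap)\pi(a),\qquad\tau(\kappa p)=\tau(p)\kappa^{-1}.
\]
Its restriction to $M\times\{1\}$ is the required trivialization. \qed

\subsection{Frames for jets}
From now on $P$ and $K$ are those of $TM$. We repeatedly use the following consequence of Poincar\'e recurrence and ergodicity.

\smallskip
\noindent\textbf{(R)} A measurable map from $P$ to a vector space or a Grassmannian, equivariant for a representation of $A$ with positive eigenvalues, is constant.
\smallskip

\noindent Indeed, recurrent points of such a representation are fixed.

Let $V_0=M\times\RR$ and $V_{r+1}=J^1V_r$. On $V_1=\RR\oplus T^*M$ we use the frame given by $1$ and the dual of the frame of $TM$.

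\begin{lemma}\label{jets}
Every $V_r$ has a constant frame over $P$. So does every invariant measurable subquotient of a finite sum of these bundles.
\end{lemma}
\begin{proof}
The bundle $V_r$ is filtered, with tensor powers of $T^*M$ as graded pieces. In an adapted trivialization its normalized cocycle takes values in an extension of $\mathsf H$ by a unipotent group, and projects to the cocycle $c$ of $TM$. By Lemma \ref{inv} its holonomies lie in this group. Their $K$-components are those of $c$, by the uniqueness argument given for the lift of $W^\chi$. So the preceding proof applies with the same $P$. By (R), invariant subbundles are constant in the resulting frames.
\end{proof}

\section{Unipotent groups along the Lyapunov foliations}

\subsection{Transition maps}

\begin{lemma}\label{wallP}
For a wall datum, a measurable function on $P$ that is constant along $F$ is constant along $W_C$.
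\end{lemma}
\begin{proof}
The $F$-invariant $L^2$ functions form an $A\times K$-invariant space. Take two $F$-invariant $K$-equivariant maps into an irreducible representation of $K$. Their inner product is constant by Lemma \ref{wall}. So each isotypic component is finite-dimensional, and the space is spanned by eigenfunctions of $A$. For an eigenfunction $f$, the quantity $|f(p)-f(q)|$ is $A$-invariant. It vanishes along $W_C$ by \eqref{lusin}.
\end{proof}

\begin{lemma}\label{orbit}
Let $S$ be a closed subgroup of a unipotent linear group. Suppose that an orbit $eS$ lies in a closed connected submanifold $Y$ and has positive measure in $Y$. Suppose also that $s\mapsto es$ is injective on a conull subset of $S$. Then this map is a diffeomorphism onto $Y$.
\end{lemma}
\begin{proof}
The stabilizer of $e$ preserves the fibers of the map and the Haar class, so it is trivial. The orbit $eS^0$ is open in $Y$. It is closed by the Kostant--Rosenlicht theorem.
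\end{proof}

Fix $C$ and $r$, and let $\cP=\cP^0\oplus\cP^1$ be given by Lemma \ref{poly} for $V_r$. By Lemma \ref{jets} it has a constant frame $\tau(p):\cV\to\cP_x$. For $q\in W_C(p)$ put $g(p,q)=\tau(q)^{-1}\tau(p)$. Then
\[
g(ap,aq)=\pi(a)g(p,q)\pi(a)^{-1}.
\]
By \eqref{lusin}, if $a$ contracts a typical pair $(p,q)$, then every weight occurring in $g(p,q)-1$ is negative at $a$. So $g$ takes values in the unipotent group corresponding to the weights that are negative on $C$.

By (R), evaluation at the base point is constant in our frames. On $\cP^0$ it is a functional $e\in\cV^*$, and evaluation at $q$, written in the frame $\tau(p)$, is $e\,g(p,q)$. Thus $q\mapsto e\,g(p,q)$ agrees almost everywhere with a smooth closed embedding of the leaf. Evaluation on $\cP^1$ shows that the frame of $V_r$ is smooth along a leaf whenever $g(p,\cdot)$ is.

\subsection{Construction of the groups}

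\begin{proposition}\label{coarse}
For each $\chi$, a simply connected nilpotent group $U^\chi$ acts freely on $P$, preserving the measure and normalized by $A\times K$. Its orbits are the leaves $W^\chi$, and the frames of all $V_r$ are smooth along them.
\end{proposition}
\begin{proof}
Take a wall datum for $\chi$, and define $\cP$ using the element $a$ near $b$. Let $g^\chi$ be the part of $g$ whose weights vanish at $b$, that is, are proportional to $\chi$. The map $g\mapsto g^\chi$ is a homomorphism. By the remark on weights, $g^\chi=1$ along $F$ and $g=g^\chi$ along $W^\chi$.

Let $\mathcal Q\subset\cP^0$ consist of the functions constant along $F$. It embeds $W_C(x)/F$ as a closed submanifold $Y$ of $\mathcal Q^*$. Its weights are proportional to $\chi$, because its elements are determined by their jets on $W_C(x)/F$. So $g$ and $g^\chi$ agree on $\mathcal Q$, and the image of $q$ in $Y$ is $e\,g^\chi(p,q)|_{\mathcal Q}$.

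Let $\nu_p$ be the image of the canonical volume of $W_C(x)/F$ under $g^\chi(p,\cdot)$. By the last formula it is a Radon measure, defined up to a scalar. For $q\in W_C(p)$ we have $\nu_q\propto\nu_p\cdot g^\chi(p,q)^{-1}$. The class of $\nu_p$ is constant along $F$, hence along $W_C$ by Lemma \ref{wallP}. So $\nu_p$ is carried by the closed group $S_p=\{u:\nu_pu\propto\nu_p\}$, and is equivalent to its Haar measure. By Lemma \ref{orbit}, $S_p$ is connected and of dimension $\dim E^\chi$. By (R) it does not depend on $p$. Call it $U^\chi$.

The leaf $W^\chi(p)$ is embedded in the orbit $eU^\chi$ and has the same dimension. So it corresponds to an open set $O_p\subset U^\chi$ containing $1$. Since $O_{ap}=\pi(a)O_p\pi(a)^{-1}$, recurrence gives $O_p=U^\chi$. Define $up$ to be the point $q\in W^\chi(p)$ with $g(p,q)=u$. By (P1) and the chain rule for $g$, this is a nonsingular action, normalized by $A\times K$. It is determined by $\cP^0$, so it does not depend on $r$.

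The Radon--Nikodym derivative of $u$ has the same law as those of its conjugates under $A$. These conjugates accumulate at the identity, so the derivative equals $1$. Finally $g(p,up)=u$ is smooth in $u$.
\end{proof}

\begin{proposition}\label{stable}
The groups $U^\chi$ with $\chi<0$ on $C$ generate a free action of a simply connected nilpotent group $U_C$ with Lie algebra $\bigoplus\fu^\chi$. Its orbit maps are diffeomorphisms onto the leaves $W_C$, and the frames of all $V_r$ are smooth along them.
\end{proposition}
\begin{proof}
The frame of $\cP$ is a constant subquotient of frames of jet bundles. So $g(p,up)$ is smooth in $u\in U^\chi$, by Proposition \ref{coarse}. Its derivative at $u=1$ is constant by (R). By the chain rule, $g(p,up)=\rho_\chi(u)$ for a representation $\rho_\chi$.

Let $S$ be the connected unipotent group generated by the images of the $\rho_\chi$. A long product of independent random elements of these images, with positive densities, has law equivalent to Haar measure on $S$. So almost every $s\in S$ equals $g(p,q)$ for some $q\in W_C(p)$. This $q$ is determined by $es$, and it determines $s$. The orbit $eS$ lies in the embedded leaf and is tangent to every $E^\chi$ in it. Lemma \ref{orbit} applies, and we put $U_C=S$.
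\end{proof}

\section{Proof of Theorem \ref{th:4}}\label{sec:5}

\subsection{The Lie algebra}
Let $\fg=\fl\oplus\bigoplus\fu^\chi$, for now only a vector space, with a $K$-invariant Euclidean norm. A \emph{letter} is an element of some $U_C$, or an element of $L$ near the identity. Its size is the norm of its logarithm. A \emph{word} is a product of a bounded number of letters.

For a smooth section $s$ of $V_r$ put $\hat s(p)=\tau(p)^{-1}s(x)$. Let $\cS$ be the span of the coordinates of all such $\hat s$. These functions are smooth along the orbits of $U_C$ and $L$. Write $Xf(p)=\frac d{dt}\big|_{t=0}f(e^{tX}p)$, and extend linearly to $X\in\fg$. Then $X\hat s(p)$ is a linear function of $\widehat{j^1s}(p)$, and this linear function is constant by (R). So $\fg$ acts on $\cS$.

Let $\varphi_i$ be the coordinates of an embedding of $M$, and put $\iota=(\widehat{j^1\varphi_i})_i$. This map records the base point and the frame. It is injective and $K$-equivariant, and $X\mapsto X\iota(p)$ is injective. Put $d(p,q)=|\iota(p)-\iota(q)|$.

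Let $r=r_n\to0$. Suppose that $e^X$ is a random letter of size $\OP(r)$, and that $p$ and $e^Xp$ are contiguous. Taylor's formula on the orbit gives, for $f\in\cS$ and every $J$,
\begin{equation}\label{taylor}
f(e^Xp)=\sum_{j<J}\frac{X^jf(p)}{j!}+\OP(r^J).
\end{equation}
This can be iterated along a word all of whose vertices are contiguous.

\begin{lemma}\label{join}
Let $p,q$ be contiguous with $d(p,q)=\OP(r)$. With probability tending to one they are joined by a word with contiguous vertices and letters of size $\OP(r)$.
\end{lemma}
\begin{proof}
Choose $y$ uniformly in the $r$-ball about the base point of $p$. Join both base points to $y$ by Lemma \ref{path}, and lift the two paths starting from $p$ and $q$. Their legs are letters of size $\OP(r)$. Their endpoints lie over $y$, and are at distance $\OP(r)$ by \eqref{taylor}. So the endpoints differ by an element of $K$ of size $\OP(r)$.
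\end{proof}

Let $X,Y$ each lie in $\fl$ or in some $\fu^\chi$. Let $w_t$ be the commutator of $e^{tX}$ and $e^{tY}$. By \eqref{taylor},
\[
f(w_tp)=f(p)+t^2(YX-XY)f(p)+\OP(t^3).
\]
By Lemma \ref{join} we also have $f(w_tp)=f(p)+Y_tf(p)+\OP(t^4)$, for a random $Y_t\in\fg$ that does not depend on $f$. Taking $f=\iota$ shows that $t^{-2}Y_t$ converges in probability. So $YX-XY$ acts at $p$ as an element of $\fg$. By (R) the resulting bilinear map $\fg\times\fg\to\fg$ does not depend on $p$.

Thus $\fg$ is a Lie algebra. It contains the Lie algebras of $L$ and of the $U_C$, and $A\times K$ acts on it by automorphisms. Differentiation of functions on $M$ identifies $\fg/\fk$ with the frame space of $TM$, again by (R). Let $\widetilde G$ be the simply connected group with Lie algebra $\fg$. Every word has a product in $\widetilde G$.

\subsection{Relations up to infinite order}
We say that contiguous points $p,q$ are \emph{linked by} a random $Y\in\fg$ if $Y=\OP(r^c)$ for some $c>0$ and
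\[
\iota(q)=\sum_{j<J}Y^j\iota(p)/j!+\OP(r^{cJ})\qquad\text{for all }J.
\]
Since $X\mapsto X\iota(p)$ is injective, $Y$ is unique up to $\OP(r^\infty)$. We record three properties.
\begin{enumerate}
\item[(a)] Points joined by a word with contiguous vertices, letters of size $\OP(r^c)$ and product $e^Y$ are linked by $Y$. This follows from \eqref{taylor} and the Campbell--Hausdorff formula.
\item[(b)] Conversely, points linked by $Y=\OP(r^c)$ are joined by such a word, with product $\exp(Y+\OP(r^\infty))$. This follows from Lemma \ref{join}, (a) and uniqueness.
\item[(c)] Hence links compose by the group law of $\widetilde G$.
\end{enumerate}

We shall use two conventions. A statement about a pair $(p,q)$ may be applied on an event, by replacing $q$ with $p$ off that event. A statement that holds for every deterministic sequence of parameters is uniform in the parameter, so it also holds for random parameters independent of $p$.

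\begin{lemma}\label{transport}
Let $p,q$ be linked by $Y=\OP(r^c)$. Let $u\in U_C$ be deterministic, and suppose there is $a\in A$ such that $\|(\Ad a)^{\pm1}\|\le r^{-c/4}$ and $u_0=aua^{-1}$ has size $O(r^{c'})$ for some $c'>0$. Then $up,uq$ are linked by $\Ad(u)Y$.

The same conclusion holds for every word with bounded letters. In particular such words preserve the relation $d(p,q)=\OP(r)$ between contiguous points.
\end{lemma}
\begin{proof}
Join $p$ to $q$ as in (b) and conjugate the word by $a$. By (c), the points $u_0ap,u_0aq$ are linked by $\Ad(u_0a)Y=\OP(r^{3c/4})$. By (b) they are joined by a new word with letters of size $\OP(r^{3c/4})$. Conjugating back gives letters of size $\OP(r^{c/2})$, and (a) applies.

For bounded $u\in U_C$, take $a\in C$ whose length is a small multiple of $\log(1/r)$. Letters in $L$ normalize all the groups of letters, so for them we conjugate the word directly.
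\end{proof}

\subsection{The relation between opposite exponents}
Fix a wall datum $(C,\chi,b,F)$ such that $-\chi$ is also a coarse exponent. The subspace $\fu^{-\chi}\oplus\fl\oplus\fu^\chi$ is a subalgebra. So for small $z=(u,w)\in U^\chi\times U^{-\chi}$ there is a unique relation
\begin{equation}\label{swap}
uw=w'\beta u'\quad\text{in }\widetilde G,\qquad w'\in U^{-\chi},\ \beta\in L,\ u'\in U^\chi,
\end{equation}
with small factors. These depend smoothly on $z$, and to first order $u'=u$, $w'=w$, $\beta=1$.

\begin{proposition}\label{exact}
For all small $z$, the relation \eqref{swap} holds between transformations of $P$.
\end{proposition}

Think of \eqref{swap} as a square with corners
\[
\gamma_0(z)=1,\qquad\gamma_1(z)=w,\qquad\gamma_2(z)=uw,\qquad\gamma_3(z)=u'.
\]
Its cycles based at these corners are the words
\[
h_{z,i}=\gamma_i(z)\,(w'\beta u')^{-1}uw\,\gamma_i(z)^{-1}.
\]
They have trivial product in $\widetilde G$.

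Let $N\subset U_C$ be the subgroup corresponding to the weights with $\lambda(b)<0$. Its orbits are the leaves of $F$. It is normal in $U_C$, and also in $U_{C'}$, where $C'$ is the chamber across the wall. So $U^\chi$, $U^{-\chi}$ and $L$ normalize the action of $N$, by the same automorphisms as in $\widetilde G$. Hence \emph{each $h_{z,i}$ commutes with $N$ exactly}.

Let $\Theta_p$ be the least squares left inverse of $X\mapsto X\iota(p)$, and put
\[
\varrho(p,q)=|\Theta_p(\iota(q)-\iota(p))|+d(p,q)^{3/2}.
\]
This function is $K$-invariant and vanishes only for $p=q$. For contiguous points and $\delta\to0$, the following are equivalent: $\varrho=\OP(\delta)$; $d=\OP(\delta)$; the points are linked by some $Y=\OP(\delta)$. In that case
\begin{equation}\label{rho}
\varrho(p,q)=|Y|+\oP(\delta).
\end{equation}
For the one nontrivial implication, $\varrho=\OP(\delta)$ gives a link $Y=\OP(\delta^{2/3})$, and then $\Theta_p(\iota(q)-\iota(p))=Y+\OP(\delta^{4/3})$.

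Let $B_t$ be the set of $z$ whose two components have size at most $t$, with normalized Lebesgue measure. Fix a Lipschitz function $\psi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\begin{lemma}\label{harnack}
Let $t_n,\delta_n\to0$. Then the functions
\[
Q_i(p)=\int_{B_t}\psi\bigl(\varrho(p,h_{z,i}p)/\delta\bigr)\,dz
\]
satisfy $Q_i-\int Q_i\to0$ in probability.
\end{lemma}
\begin{proof}
Conjugation by $K$ preserves $B_t$, so $Q_i$ is a function on $M$. We verify the two hypotheses of Lemma \ref{wall} with time $m=\lfloor\varepsilon_0\log(1/\delta)\rfloor$, for a small constant $\varepsilon_0$. It suffices to treat $f(p)=\psi(\varrho(p,hp)/\delta)$, where $h=h_{z_n,i}$ and $z_n$ is deterministic. We use links with $r=\delta$. On the set $E=\{f>0\}$, the points $p,hp$ are linked by some $X=\OP(\delta)$.

A $\delta^c$-step in $M$ lifts to points $p,q$ linked by $Y=\OP(\delta^c)$. By Lemma \ref{transport}, $hp$ and $hq$ are linked by the same $Y$. So if $p\in E$, then $q,hq$ are linked by $\Ad(e^Y)X=X+\oP(\delta)$. By \eqref{rho} and the symmetry between $p$ and $q$, we get $f(p)-f(q)=\oP(1)$. This is the first hypothesis.

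Let $\Omega_m\subset N$ consist of the elements whose conjugate by $b_m$ has size at most $1$. For small $\varepsilon_0$, Lemma \ref{transport} applies to $v\in\Omega_{2m}$ with $a=b_{3m}$. So if $p\in E$, the points $vp$ and $hvp=vhp$ are linked by $\Ad(v)X$. If also $vp\in E$, then $|\Ad(v)X|\le2\delta+\oP(\delta)$.

Let $E_\eta$ be the set of $p\in E$ for which $\{v\in\Omega_{2m}:vp\in E\}$ has relative measure less than $\eta$. Then $E_\eta$ has measure $O(\eta)$. To see this, choose $\Omega'$ of comparable measure with $\Omega'\Omega'^{-1}\subset\Omega_{2m}$. For every $q$ the set $\{v\in\Omega':vq\in E_\eta\}$ has measure at most $\eta|\Omega_{2m}|$, and we integrate over $q$.

Identify $\Omega_{2m}$ with the unit ball by conjugation. Then $v\mapsto\delta^{-1}\Ad(v)X$ is a polynomial of bounded degree. For $p\in E\setminus E_\eta$, off an event of probability $o(1)$, it is bounded by $3$ on a set of relative measure $\eta/2$. Its coefficients are therefore bounded in terms of $\eta$. In these coordinates $\Omega_m$ shrinks to the origin. Since $\eta$ is arbitrary, $\Ad(v)X=X+\oP(\delta)$ on $E$, for $v\in\Omega_m$.

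Hence $f\circ v-f\to0$ in probability on $E$. Since $f\circ v$ is nonnegative and has the same integral as $f$, this also holds off $E$. This is the second hypothesis.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exact}]
Put $C_2=2\cdot5^{\dim U^\chi+\dim U^{-\chi}}$ and $\varepsilon=1/(10C_2)$. Let $\Delta(t)$ be the least $\delta\ge0$ such that, for each $i$, the set of $(z,p)\in B_t\times P$ with $\varrho(p,h_{z,i}p)>\delta$ has measure at most $\varepsilon$. By property (a),
\begin{equation}\label{flat}
\Delta(t)=O(t^J)\quad\text{for every }J.
\end{equation}

\smallskip\noindent\emph{Step 1: subdivision.}
Let $t=t_n\to0$, and let $\delta=\delta_n\to0$ be positive with $\delta\ge\Delta(t)$. We show that for every sequence $z=(u,w)\in B_{3t/2}$,
\begin{equation}\label{double}
d(uwp,w'\beta u'p)=\OP(\delta).
\end{equation}
Write $u=u_1u_2$ and $w=w_1w_2$. Choose $\log u_2$ and $\log w_1$ at random, uniformly in the balls of radius $t/5$ about $\frac12\log u$ and $\frac12\log w$. Apply \eqref{swap} four times:
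\begin{align*}
z_1&=(u_2,w_1), & u_2w_1&=w_1'\beta_1u_2';\\
z_0&=(u_2',w_2), & u_2'w_2&=w_2'\beta_0u_2'';\\
z_2&=(u_1,w_1'), & u_1w_1'&=w_1''\beta_2u_1';\\
z_3&=(\tilde u,\tilde w), & \tilde u\tilde w&=\tilde w'\beta_3\tilde u',
\end{align*}
where $\tilde u=(\beta_1\beta_0)^{-1}u_1'\beta_1\beta_0$ and $\tilde w=\beta_0^{-1}w_2'\beta_0$. In $\widetilde G$ this gives
\begin{equation}\label{chain}
\begin{split}
uw&=u_1w_1'\beta_1u_2'w_2=w_1''\beta_2u_1'\beta_1u_2'w_2\\
&=w_1''\beta_2\beta_1\beta_0\,\tilde u\tilde w\,u_2''
=w_1''\beta_2\beta_1\beta_0\,\tilde w'\beta_3\,\tilde u'u_2''.
\end{split}
\end{equation}
By uniqueness in \eqref{swap}, $\tilde u'u_2''=u'$. Since $L$ normalizes $U^{-\chi}$, the last word equals $w'\beta u'$ as a transformation.

After rescaling by $t$, each $z_i$ is $C^1$-close to an affine isometric function of $(\log u_2,\log w_1)$. So $z_i$ lies in $B_t$ and has density at most $C_2$ there. Put $p_i=\gamma_i(z)p$. These four points do not depend on the subdivision. Call the subdivision \emph{good} if $\varrho(p_i,h_{z_i,i}p_i)\le2\delta$ for all $i$. Given $p$, the probability that it is not good is at most
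\[
C_2\sum_i(1-Q_i(p_i))\le4C_2\varepsilon+\oP(1)=\tfrac25+\oP(1),
\]
by Lemma \ref{harnack} and the choice of $\delta$.

Now apply the words in \eqref{chain} to $p$. The square $z_i$ is used at a place where its $i$-th corner is $p_i$. For $i=0,1,3$ this is exact, the corners being $p$, $w_1w_2p$ and $\tilde u'u_2''p$. For $i=2$ the corner is $u_1w_1'\beta_1u_2'w_2p$. On the good event it is $\OP(\delta)$-close to $p_2$, by the relation for $z_1$.

By the last assertion of Lemma \ref{transport}, each equality in \eqref{chain} therefore holds at $p$ up to $\OP(\delta)$ on the good event. For most $p$ this event has conditional probability at least $1/2$. The left side of \eqref{double} does not depend on the subdivision, so \eqref{double} follows.

\smallskip\noindent\emph{Step 2: $\Delta$ vanishes.}
There is $T$ with $\Delta(3t/2)\le T\Delta(t)$ for all small $t$. Otherwise we could choose $t_n\to0$ and positive $\delta_n\ge\Delta(t_n)$ with $\delta_n/\Delta(3t_n/2)\to0$. Step 1 and Lemma \ref{transport} would give $\varrho(p,h_{z,i}p)=\OP(\delta_n)$, uniformly for $z\in B_{3t_n/2}$. This contradicts the definition of $\Delta$. Hence $\Delta(t)\le T^j\Delta((2/3)^jt)$ for all $j$. By \eqref{flat}, $\Delta(t)=0$ for small $t$.

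\smallskip\noindent\emph{Step 3: exactness.}
Fix such a $t$. The measure of $\{z\in B_t:h_{z,i}p\ne p\}$ is a function of $p$ that is invariant under $K$ and $N$. By Lemma \ref{wall} it is constant, so it is at most $\varepsilon$ almost everywhere. Now fix $z\in B_{3t/2}$. By the count in Step 1, for almost every $p$ most subdivisions satisfy $h_{z_i,i}p_i=p_i$ for all $i$. For these, every equality in \eqref{chain} holds exactly at $p$.
\end{proof}

\subsection{Proof of Theorem \ref{th:4}}
For $g\in\widetilde G$ near $1$, write $g=u\beta w$ with small $u\in U_C$, $\beta\in L$, $w\in U_{-C}$. Let $\theta_C(g)$ be the transformation $u\beta w$ of $P$.

Suppose that $C'$ is adjacent to $C$ across $\ker\chi$, with $\chi<0$ on $C$. Let $N$ and $N'$ correspond to the weights that are negative and positive on the common face. Then
\[
U_C=NU^\chi,\quad U_{-C}=U^{-\chi}N',\quad U_{C'}=NU^{-\chi},\quad U_{-C'}=U^\chi N',
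\]
where $U^{-\chi}$ is trivial if $-\chi$ is not an exponent. By Proposition \ref{exact}, $\theta_C=\theta_{C'}$ near $1$. So all chambers give the same germ $\theta$.

By construction $\theta(ug)=u\theta(g)$ for small $u$ in $L$ or in any $U_C$. Hence $\theta$ is a continuous local homomorphism into the group of measure preserving transformations of $P$. It extends to the simply connected group $\widetilde G$. Properties (1)--(3) were obtained in Propositions \ref{coarse} and \ref{stable} and in the construction of $\fg$. \qed

\end{document}
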